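\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Cubic NLS in $L^\infty$]{Global well-posedness for the renormalized 1D cubic nonlinear Schr\"odinger equation in $L^\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The one dimensional cubic nonlinear Schr\"odinger equation, focusing or defocusing, is shown to be globally well posed for all bounded measurable data, and for all uniformly locally square integrable data, once an explicit time dependent phase is removed. Well-posedness means that the $L^2$ flow has a unique continuous extension. No decay, smoothness or smallness is assumed. The phase is a weighted space-time $L^2$ integral of the free solution, so the linear equation determines exactly when it diverges. For data with any positive amount of uniformly local regularity, in particular for bounded H\"older continuous data, the original equation is globally well posed without renormalization. This threshold is sharp.
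\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the Cauchy problem
\begin{equation}\label{NLS}
iu_t+u_{xx}=2\sigma|u|^2u,\qquad u|_{t=0}=\phi,
\end{equation}
on the real line, in the defocusing case $\sigma=1$ and in the focusing case $\sigma=-1$.

Tsutsumi \cite{Ts} proved global well-posedness in $L^2$. Data outside $L^2$ have been studied along two lines. The first assumes no smoothness. Zhou \cite{Zh} found a local theory in $L^p$, $1<p<2$, in which $U(-t)u(t)$ stays in $L^p$; here $U(t)=e^{it\pa_x^2}$. Hyakuna obtained such a theory for slowly decaying data, locally in time for $2<p<4$ \cite{H1} and globally for $2<p<13/6$ \cite{H2}. The second line trades decay for smoothness \cite{DSS1,DSS2,Sch,K1}. Without any decay, global existence was open until recently even for $\phi=\cos x+\cos\sqrt2x$. Kotani, Wang, Xu and Zhang \cite{KWXZ} have now constructed global flows for sufficiently smooth bounded data. Klaus \cite{K2} has treated the defocusing equation in the modulation space $M^{\infty,1}$, which contains the H\"older space $C^\alpha$ for $\alpha>1$ but not for $\alpha<1$.

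Both lines lead to $L^\infty$, where there is neither decay nor smoothness. There the usual theory breaks down. The function
\begin{equation}\label{chirp}
u(t,x)=(1-t)^{-1/2}\exp\Big(-\frac{ix^2}{4(1-t)}+2i\sigma\log(1-t)\Big)
\end{equation}
solves \eqref{NLS} with $|\phi|=1$. As $t\to1$ it concentrates at a point, as the free solution does \cite{BS}, and its phase diverges (compare \cite{KPV}). We show that, in a topology which averages over time, a divergent phase depending only on $t$ is the only obstruction to a global theory. We also compute this phase.

We use the following notation. The space $L^2_\ul$ has the norm $\|\phi\|_{\ul}=\sup_y\|\phi\|_{L^2(y,y+1)}$ and contains $L^p$ for $2\le p\le\infty$. The ball $\B_A=\{\|\phi\|_\ul\le A\}$ always carries the topology of $L^2_\loc$. We fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and write $\phi_R=\chi(\cdot/R)\phi$. The norm of $H^\alpha_\ul$ is $\sup_y\|\chi(\cdot-y)\phi\|_{H^\alpha}$, and $H^{-1}(I)$ is the dual of $H^1_0(I)$. Let $Z\subset L^1_\loc(\R;H^{-1}_\loc)$ be the Fr\'echet space defined by the seminorms
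\[
\|v\|_T=\sup_{0<\tau\le T}\frac1\tau\int_{-\tau}^{\tau}\|v(t)\|_{H^{-1}(-T,T)}\,dt,\qquad T\ge1.
\]
With $g(x)=\pi^{-1/4}e^{-x^2/2}$ we put
\begin{equation}\label{Gamma}
\Gamma_\phi(t)=\int_0^t\!\int_\R|U(t')g|^2\,|U(t')\phi|^2\,dx\,dt'.
\end{equation}
This may be infinite when $\phi\notin L^2$. For $\phi\in L^2$ we denote Tsutsumi's solution by $u[\phi]$ and set
\[
v[\phi](t)=e^{4i\sigma\Gamma_\phi(t)}u[\phi](t).
\]
It solves the renormalized equation
\begin{equation}\label{RNLS}
iv_t+v_{xx}=2\sigma\big(|v|^2-2\dot\Gamma_\phi(t)\big)v,\qquad v|_{t=0}=\phi .
\end{equation}

\begin{defn}\label{WP}
We call \eqref{RNLS} globally well posed in $L^2_\ul$ if the map $\phi\mapsto v[\phi]$ extends from $L^2$ to a map $L^2_\ul\to Z$ which is continuous on every $\B_A$, and if for all $\phi\in L^2_\ul$ and $T\geq 1$
\begin{equation}\label{data}
\lim_{\tau\to0}\frac1\tau\int_{-\tau}^\tau\|v[\phi](t)-\phi\|_{H^{-1}(-T,T)}\,dt=0 .
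\end{equation}
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
For $\sigma=1$ and for $\sigma=-1$, the Cauchy problem \eqref{RNLS} is globally well posed in $L^2_\ul(\R)$. In particular, every $\phi\in L^\infty(\R)$ has a global solution.
\end{thm}

\begin{rem}
The extension is unique, because $L^2\cap\B_A$ is dense in $\B_A$. All approximations of $\phi$ within a ball $\B_A$ lead to the same solution, and the right hand sides of \eqref{RNLS} converge to the same distribution. Solutions below $L^2$ are defined by continuous extension in \cite{HKV} as well. We do not claim uniqueness among all weak solutions, nor that $U(-t)v(t)$ stays in $L^2_\ul$. The counterterm in \eqref{RNLS} is a local analogue of Wick ordering on the torus \cite{Bo,Ch,GO}.
\end{rem}

The theorem rests on a quantitative statement: distant data affect the renormalized solution very little.

\begin{prop}\label{local}
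Let $A,T,R\ge1$. If $\phi,\phi'\in\B_A\cap L^2$ agree on $[-R,R]$, then
\[
\|v[\phi]-v[\phi']\|_T\le C_{A,T}\,R^{-1/50}.
\]
\end{prop}

We now return to the original equation \eqref{NLS}. For $\phi\in L^2_\ul$ let
\[
T^*(\phi)=\sup\{t\ge0:\Gamma_\phi(t)<\infty\}.
\]
This time is determined by the linear equation alone. For the data in \eqref{chirp} it equals $1$.

\begin{cor}\label{life}
Let $\phi\in L^2_\ul$ and $u^R=u[\phi1_{[-R,R]}]$.
\begin{enumerate}
\item If $T<T^*(\phi)$, then $u^R\to e^{-4i\sigma\Gamma_\phi}v[\phi]$ in $L^1(0,T;H^{-1}_\loc)$ as $R\to\infty$.
\item Let $R_k=k^{100}$. For almost every $t>T^*(\phi)$, the set of limit points of $u^{R_k}(t)$ in $H^{-1}_\loc$ is $\{e^{i\beta}v[\phi](t):\beta\in\R\}$. Thus $u^R(t)$ has no limit unless $v[\phi](t)=0$.
\item $T^*(\phi)=\infty$ if $\phi\in L^p$ with $2\le p<\infty$. The same holds almost surely if $\phi$ is a random element of $\B_A$ with a translation invariant law.
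\end{enumerate}
\end{cor}

Any positive regularity removes both the renormalization and the averaging in time.

\begin{cor}\label{holder}
Let $\alpha>0$ and $\sigma=\pm1$. The map $\phi\mapsto u[\phi]$ extends from $L^2\cap H^\alpha_\ul$ to a map $H^\alpha_\ul\to C(\R;H^{-1}_\loc)$ which is continuous on bounded sets for the topology of $L^2_\loc$. This covers all bounded H\"older continuous data. The statement is false for $\alpha=0$.
\end{cor}

In the focusing case the phase is invisible to the vortex filament associated with $u$ \cite{Ha}. Banica and Vega \cite{BV} used this to continue small perturbations of the self-similar filament through its corner. Our argument gives a global evolution for a class containing all smooth curves of bounded curvature.

\begin{cor}\label{filament}
Let $\mathbf c_0:\R\to\R^3$ be a smooth unit speed curve whose curvature satisfies $\int\kappa^2(1+x^2)^{-1}dx<\infty$. Multiply its curvature vector, written in a parallel frame, by $\chi(x/R)$, keeping the curve fixed on $[-R,R]$. Let $\mathbf c_R$ be the evolution of the resulting curve under $\mathbf c_t=\mathbf c_x\times\mathbf c_{xx}$. Then $\mathbf c_R$ converges locally uniformly on $\R^2$ as $R\to\infty$.
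\end{cor}

The proof uses the Lax pair. If two data agree on $[-R,R]$, the quotient of their fundamental matrices is an entire function of the spectral parameter. The main observation is that it is bounded on a disc of radius comparable to $R$, using nothing but masses of size $O(R)$ (Lemma \ref{loc}). Applying this along every ray, we show that mass is transported as in the linear equation. Hence it rarely concentrates, and the quotient is close to a constant diagonal matrix, which gives the phase. The entire fundamental matrix normalized at a point is also the basic object in \cite{BM}. Weyl functions were used for non-decaying data in \cite{Ko,KWXZ}, their exponential locality goes back to \cite{Si}, and local conservation laws with a spectral parameter are central in \cite{HKV}.

\section{Key Lemmata}
By the symmetry $u(t)\mapsto\overline{u(-t)}$ we consider only $t>0$. We fix $A,T\ge1$. Constants in $\lesssim$ and $O(\cdot)$ depend only on $A$ and $T$. Primes refer to a second datum $\phi'$ and never to derivatives. In Sections 2.1--2.3 the data belong to $C_c^\infty$, so that the solutions are smooth and of Schwartz class in $x$.

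\subsection{Jost solutions}
Equation \eqref{NLS} is the compatibility condition of $\psi_x=P\psi$ and $\psi_t=Q\psi$, where
\begin{equation}\label{Lax}
P=\begin{pmatrix}-iz&u\\ \sigma\bar u&iz\end{pmatrix},\qquad
Q=\begin{pmatrix}-2iz^2-i\sigma|u|^2&2zu+iu_x\\ \sigma(2z\bar u-i\bar u_x)&2iz^2+i\sigma|u|^2\end{pmatrix}.
\end{equation}
Write $\theta=xz+2tz^2$ and $\eta=\im z$, so that $\im\theta=\eta(x+4t\re z)$.

We recall some classical facts \cite{FT}. For $\eta>0$ there are solutions $e^{-i\theta}m(t,x,z)$ and $e^{i\theta}n(t,x,z)$ of both equations, with $m\to(1,0)^{\top}$ as $x\to-\infty$ and $n\to(0,1)^{\top}$ as $x\to+\infty$. The vectors $m,n$ are bounded and analytic in $z$. The determinant $a(z)=\det(m,n)$ does not depend on $(t,x)$, and $m\to(a,0)^{\top}$ as $x\to+\infty$. As $z\to\infty$, uniformly in $x$, we have $m_2=O(|z|^{-1})$ and
\[
m_1=1+\frac{i\sigma}{2z}M_-(t,x)+O(|z|^{-2}),\qquad M_-(t,x)=\int_{-\infty}^x|u(t,y)|^2dy,
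\]
with constants which here depend on $u(t)$.

Put $J=|m_1|^2-\sigma|m_2|^2$. Then $J_x=4\sigma\eta|m_2|^2$ and $J>0$. Define
\[
w=\frac{m_2}{m_1},\quad q=\frac{|m_2|^2}{J},\quad V=\sigma\log|m_1|,\quad H=\frac\sigma2\log J,\quad \Lambda=\sigma\log|a| .
\]
We have $V-H=-\frac\sigma2\log(1-\sigma|w|^2)$, and
\begin{equation}\label{H}
\begin{gathered}
H_x=2\eta q,\qquad 0\le H\le\min(V,\Lambda),\\
\int_\R q\,dx=\frac{\Lambda}{2\eta},\qquad \big|\log|m|-\sigma H\big|\le q .
\end{gathered}
\end{equation}
The function $H$ is superharmonic in $z$. Indeed, it equals $-\log|m|$ if $\sigma=-1$, and $\log|m_1|+\frac12\log(1-|w|^2)$ with $|m_1|\ge1$ if $\sigma=1$.

A tilde denotes the same quantities with $(n_2,n_1)$ in place of $(m_1,m_2)$ and the mass to the right of $x$ in place of $M_-$. They are the untilded quantities of the solution $u(t,-x)$, evaluated at $(-x,-\bar z)$. So each statement below has a mirror image.

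Fix $\eta>0$ and let $z_k$ be the zeros of $m_1$ above the line $\R+i\eta$. There are finitely many, and none if $\sigma=1$. For $\im z>\eta$ the Poisson--Jensen formula gives
\begin{equation}\label{PJ}
m_1(z)=\prod_k\frac{z-z_k}{z-\bar z_k-2i\eta}\,\exp\Big(\frac{i\sigma}{\pi}\int\frac{V(s+i\eta)}{z-s-i\eta}\,ds\Big).
\end{equation}
Letting $z\to i\infty$ we obtain the trace formula
\begin{equation}\label{trace}
M_-=4\sum_k(\im z_k-\eta)+\frac2\pi\int V(s+i\eta)\,ds .
\end{equation}
In the same way $\frac2\pi\int\Lambda(s+i\eta)ds\le\|\phi\|_{L^2}^2$, with equality if $a$ has no zeros above the line.

Let $\ell>0$ and $\omega(s)=(4\ell\cosh(\pi s/2\ell))^{-1}$. This is the density of harmonic measure on the upper side of the strip $0<\eta<2\ell$, seen from $i\ell$, and $\int\omega=1/2$. For a function $f(z)$ we set
\[
\D f(s)=\frac4\pi\Big(f(s+i\ell)-\int\omega(s-r)f(r+2i\ell)\,dr\Big).
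\]
We write $\D^+$ for the same expression with a plus sign. Finally let
\[
\nu(t,x;s)=\D[H(t,x,\cdot)](s),\qquad d(t,x)=M_-(t,x)-\int\nu(t,x;s)\,ds .
\]
One should think of $\nu$ as the density of the mass which lies to the left of $x$ and has velocity $-4s$. The deficit $d$ is the mass which this density misses.

\begin{lem}\label{rep}
We have $d\ge0$. There is $c>0$ such that, if $\lambda\ge4\ell$ and $d(t,x)\le c\lambda$, then $|w(t,x,i\lambda)|\le1$ and
\[
m_1(t,x,i\lambda)=\exp\Big(\frac{i\sigma}2\int\frac{\nu(t,x;s)}{i\lambda-s}\,ds+O\Big(\frac{d}{\lambda}+\frac{\ell\|\phi\|_{L^2}^2}{\lambda^2}\Big)\Big).
\]
\end{lem}

\begin{proof}
A nonnegative superharmonic function dominates the Poisson integral of its values on a horizontal line. Hence $I(\eta)=\frac2\pi\int H(s+i\eta)ds$ is nondecreasing, and $\int\nu\,ds=2I(\ell)-I(2\ell)\le I(\ell)\le I(2\ell)$. By \eqref{trace}, for $\eta=\ell$ and $\eta=2\ell$,
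\begin{equation}\label{deficit}
0\le4\sum_k(\im z_k-\eta)+\frac2\pi\int(V-H)(s+i\eta)\,ds=M_--I(\eta)\le d .
\end{equation}
For both values of $\eta$, \eqref{PJ} therefore gives
\[
m_1(i\lambda)=\exp\Big(\frac{i\sigma}\pi\int\frac{H(s+i\eta)}{i\lambda-s-i\eta}\,ds+O(d/\lambda)\Big).
\]
Taking moduli we get $V(i\lambda)\le H(i\lambda)+O(d/\lambda)$, so $|w|\le1$. The kernel differs by $O(\ell/\lambda^2)$ from $(i\lambda-s)^{-1}$, and also from the convolution of this function with $2\omega$. Now divide the square of the identity for $\eta=\ell$ by the identity for $\eta=2\ell$.
\end{proof}

\subsection{Data with bounded local mass}
The linear approximation of $w(0,y,z)$ is
\[
w_0(y,z)=\sigma\int_{-\infty}^ye^{2iz(y-x)}\overline{\phi(x)}\,dx .
\]

\begin{lem}\label{zero}
Let $\phi,\phi'\in\B_A$ and $\eta,\ell\ge100A^2$. At $t=0$ the following hold.
\begin{enumerate}
\item $|w|\le2A\eta^{-1/2}\le\frac15$ and $\|w-w_0\|_{L^2_y}\le2A^2\eta^{-1}\|w\|_{L^2_y}$.
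\item $\int|w(0,y,s+i\eta)|^2ds\lesssim1$ and $d(0,y)\lesssim1$ for all $y$.
\item If $\phi=\phi'$ on $[y-D,y]$ with $D\ge1$, then $|w-w'|(y)\le e^{-\eta D}|w-w'|(y-D)$.
\end{enumerate}
Moreover $\int\D\Lambda\,ds=\|\phi\|_{L^2}^2$, and at every $(t,x)$ the logarithms of $|m|$, $|n|$ and $|a|$ are $O(1+\|\phi\|_{L^2}^2/\eta)$.
\end{lem}

\begin{proof}
The Riccati equation $w_y=2izw+\sigma\bar\phi-\phi w^2$ gives
\[
|w-w_0|\le e*(|\phi||w|^2),\qquad e(y)=e^{-2\eta y}1_{y>0}.
\]
We have $e*|\phi|^2\le2A^2$, and hence $e*|\phi|\le A\eta^{-1/2}$. A continuity argument starting from $y=-\infty$ proves the first bound in (1). By Cauchy--Schwarz, $|w-w_0|^2\le8A^4\eta^{-1}e*|w|^2$, which proves the second.

Plancherel's theorem gives $\|w_0\|_{L^2_s}\lesssim1$. Minkowski's inequality gives $\sup_y\|w-w_0\|_{L^2_s}\le2A^2\eta^{-1}\sup_y\|w\|_{L^2_s}$. This proves the first bound in (2). By (1), $m_1(0,y,\cdot)$ has no zeros with $\im z\ge100A^2$. So \eqref{deficit} gives $d\le2(M_--I(\ell))\lesssim\int|w|^2ds$. Statement (3) follows by integrating $(w-w')_y=(2iz-\phi(w+w'))(w-w')$.

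Since $a=m_1n_2(1-w\tilde w)$ has no zeros with $\im z\ge100A^2$, we get $\int\D\Lambda=\|\phi\|_{L^2}^2$. By (1) and \eqref{H}, $\Lambda\lesssim\eta\|w_0\|_{L^2_y}^2\lesssim\|\phi\|_{L^2}^2/\eta$. If $\sigma=-1$, then $|a|\le|m|\le1$ everywhere. If $\sigma=1$, then $1\le|m|\le\sqrt2e^V$, and $V\le\|\phi\|_{L^2}^2/\eta$ by \eqref{PJ} and \eqref{trace} at height $\eta/2$.
\end{proof}

\subsection{Comparison of two solutions}
Suppose that $\phi=\phi'$ on $[X-D,X+D]$. Let $F(t,x,z)$ be the matrix solution of the Lax pair with $F(0,X,z)=\mathrm{Id}$, and put
\[
G=F'F^{-1}.
\]
The matrix $G$ is entire in $z$, has determinant $1$, and equals $\mathrm{Id}$ on $\{0\}\times[X-D,X+D]$. The symmetry of \eqref{Lax} gives $G_{22}(\bar z)=\overline{G_{11}(z)}$ and $G_{21}(\bar z)=\sigma\overline{G_{12}(z)}$. In particular
\begin{equation}\label{real}
|G_{11}|^2=1+\sigma|G_{12}|^2\qquad(z\in\R).
\end{equation}
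From $G_x=P'G-GP$ we obtain
\begin{equation}\label{ode}
(\pa_x+2iz)G_{12}=u'G_{22}-uG_{11},\qquad \pa_xG_{11}=u'G_{21}-\sigma\bar uG_{12}.
\end{equation}

\begin{lem}\label{loc}
Let $M=\|\phi\|_{L^2}^2+\|\phi'\|_{L^2}^2$. If $|x+4t\re z-X|\le D/2$, then
\[
\log\|G(t,x,z)\|\le C(1+Mt/D)
\]
with an absolute constant $C$.
\end{lem}

\begin{proof}
We may assume $X=0$. Let $\eta>0$ and $aa'\neq0$. The function $Ge^{-i\theta}m$ solves the Lax pair of $u'$ and equals $e^{-i\theta}m$ on $\{0\}\times[-D,D]$. Expand it in the basis $e^{-i\theta}m'$, $e^{i\theta}n'$. The coefficients are Wronskians, and each may be evaluated at any point of that segment. Treating $n$ likewise, we find at the point $(t,x)$
\begin{align*}
a'Gm&=\det(m,n')(0,0)\,m'+e^{2izD+2i\theta}\det(m',m)(0,-D)\,n',\\
a'Gn&=\det(m',n)(0,0)\,n'+e^{2izD-2i\theta}\det(n,n')(0,D)\,m' .
\end{align*}
In the vertical strip $|x+4t\re z|\le D$ both exponentials have modulus at most $1$. We solve for $G$ using $\det(m,n)=a$. If $\sigma=-1$, all Jost vectors have length at most $1$. If $\sigma=1$, then $|a|,|a'|\ge1$, $|m|\le\sqrt2e^V$ and $|n|\le\sqrt2e^{\tilde V}$.

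In both cases $\log\|G\|\le C+W$ in the upper half of the strip, where $W$ is a sum of a bounded number of functions of the types $\Lambda,V,\tilde V$. By the trace formula, $\int W(s+i\eta)ds\le CM$ for every $\eta>0$. Also $\|G(\bar z)\|=\|G(z)\|$. Now $\log\|G\|$ is subharmonic in the whole plane, and averaging it over the disc of radius $D/8t$ about $z$ proves the lemma.
\end{proof}

\begin{lem}\label{off}
Let $s\in\R$ and $K\ge1$. Suppose that $\|G(t,x,z)\|\lesssim1$ for $|x|\le K+1$ and $|z-s|\le2N$. Then $\varepsilon(x)=\sup_{|z-s|\le N}(|G_{12}|+|G_{21}|)$ satisfies
\[
\int_{|x|\le K}\varepsilon^2dx\lesssim\frac{\mu}{N^2},\qquad \mu=1+\int_{|x|\le K+1}\big(|u(t)|^2+|u'(t)|^2\big)dx .
\]
\end{lem}

\begin{proof}
Let $\beta$ be a Lipschitz cutoff, equal to $1$ on $[-K,K]$ and to $0$ for $|x|\geq K+1$. The function $f(z)=\beta G_{12}(\cdot,z)$ is analytic with values in $L^2$. By \eqref{ode},
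\[
2|\im z|\,\|f(z)\|_{L^2}\le\|(\pa_x+2iz)f(z)\|_{L^2}\lesssim\mu^{1/2}.
\]
On the circle $|z-s|=2N$ we have $|(z-s)^2-4N^2|=4N|\im z|$. The maximum principle for $((z-s)^2-4N^2)f(z)$ gives $\|f(z)\|_{L^2}\lesssim\mu^{1/2}/N$ for $|z-s|\le3N/2$. The same holds for $G_{21}$. By Cauchy's formula, $\varepsilon(x)^2$ is bounded by a multiple of the mean of $|G_{12}|^2+|G_{21}|^2$ over $|z-s|=3N/2$.
\end{proof}

\subsection{The counterterm in phase space}
For a unit vector $f\in L^2$ define the spectrogram
\[
S_f\phi(y,s)=\frac1\pi\Big|\int\phi(x)\overline{f(x-y)}e^{2isx}dx\Big|^2,\qquad S=S_g .
\]
Its integral in $s$ is $\int|\phi(x)|^2|f(x-y)|^2dx$. For $\phi\in L^2$, its integral in $y$ is the convolution of $\frac1\pi|\int\phi e^{2isx}dx|^2$ with a probability density depending only on $f$. For $g_\eta(x)=2\sqrt\eta\,e^{2\eta x}1_{x<0}$ this density is $\eta/\pi(s^2+\eta^2)$, and
\begin{equation}\label{w0S}
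2\eta|w_0(y,s+i\eta)|^2=\tfrac\pi2S_{g_\eta}\phi(y,s).
\end{equation}
The Fourier transform of $S_f\phi$ is the ambiguity function of $\phi$ times the complex conjugate of that of $f$ (see \cite{Gr}). Consequently
\begin{equation}\label{swap}
S_f\phi*S_gg=S\phi*S_fg .
\end{equation}

\begin{lem}\label{lin}
Let $\phi,\phi'\in\B_A$ and $0<t\le T$. Then
\[
\Gamma_\phi(t)=\iint k_t\,S\phi\,dy\,ds,\qquad k_t(y,s)=\frac{1_{\{0<y/4s<t\}}}{4|s|}\le\frac t{|y|}.
\]
If $\phi=\phi'$ on $[-R,R]$, then $\iint_{|y|\le R-\sqrt R}k_t|S\phi-S\phi'|\lesssim R^{-10}$.
\end{lem}

\begin{proof}
By Galilean invariance, $S\phi(4ts,s)=\frac1\pi|\int U(t)\phi\,\overline{U(t)g}\,e^{2isx}dx|^2$. Integrating in $s$ and $t$ gives the formula. For $|y|\le R-\sqrt R$, the integrals defining $S\phi$ and $S\phi'$ are $O(1)$ in $L^2_s\cap L^\infty_s$, and they differ by $O(R^{-20})$ in this space. Use the $L^\infty_s$ bound and $\int k_tdy=t$ for $|s|\le1$. Use the $L^2_s$ bound and $k_t\le1$ for $|s|\ge1$.
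\end{proof}

\section{Proof of the well-posedness results}
Let $R\ge R_0(A,T)$ be large, and put
\[
L=R^{7/20},\qquad \ell=R^{3/10},\qquad\text{so that}\quad R=L^2\ell .
\]
In Sections 3.1 and 3.2 all data lie in $\B_A\cap C_c^\infty$, and $R^{-5}\le t\le T$.

\subsection{Non-linear estimates}
The first lemma says that the flow of mass with velocity $-4s$ depends only on the data near the foot of the corresponding ray.

\begin{lem}\label{comp}
Let $s\in\R$, $|X-4ts|\le L$, $D\ge100L$ and $N=D/200t$. Suppose that $\phi=\phi'$ on $[X-D,X+D]$ and that $M=1+\|\phi\|_{L^2}^2+\|\phi'\|_{L^2}^2\le100A^2D$. Then $\|G\|\lesssim1$ for $|x|\le4L$ and $|z-s|\le2N$. If in addition $\eta\ge\ell$, then
\begin{equation}\label{key}
\Big|G\frac{m(t,x)}{m_1(0,X)}-\frac{m'(t,x)}{m_1'(0,X)}\Big|\lesssim e^{-\eta D/2}\Big|\frac{m'(t,x)}{m_1'(0,X)}\Big| .
\end{equation}
Finally, the function $h(x,z)=H(t,x,z)-H(0,X,z)$ satisfies
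\begin{equation}\label{flux}
\frac1L\int_{|x|\le3L}|\D(h'-h)(s)|\,dx\lesssim\frac{Mt^2}{LD^2}+\frac{\D^+(\Lambda+\Lambda')(s)}{L\ell}+D^{-100}.
\end{equation}
\end{lem}

\begin{proof}
For these $x$ and $z$ we have $|x+4t\re z-X|\le D/8$. So Lemma \ref{loc} bounds $G$, and hence $G^{-1}$. With $\vartheta=\theta-zX$ we have $|\im\vartheta|\le\eta D/8$ and
\[
\frac{m(t,x)}{m_1(0,X)}=e^{i\vartheta}F\binom1{w(0,X)} .
\]
The left side of \eqref{key} is therefore at most $|e^{i\vartheta}|\,\|F'\|\,|w-w'|(0,X)$. Expressing $F'$ through the Jost solutions and using Lemma \ref{zero}, we bound this by $C\exp(-\frac34\eta D+CM/\eta)$. The vector on the right of \eqref{key} has length at least $ce^{-CM/\eta}$. Since $M\lesssim D$ and $\eta$ is large, \eqref{key} follows.

Now let $|x|\le 3L$, $|z-s|\le N$ and $\eta\in\{\ell,2\ell\}$. At $(0,X)$ the difference $V-H$ is a smooth function of $w$, so it is the same for both data up to $O(e^{-\eta D})$. Thus \eqref{H} and \eqref{key} give
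\[
\sigma(h'-h)=\log\frac{|Gm|}{|m|}+O(q+q'+D^{-100}),
\]
with $m,q,q'$ taken at $(t,x)$. Let $\varepsilon(x)$ be as in Lemma \ref{off}.

Suppose first that $\varepsilon(x)$ is below a small constant. Since $G_{11}G_{22}=1+O(\varepsilon^2)$, the function $f=\log|G_{11}|$ is bounded and harmonic on the disc. By \eqref{real} it is $O(\varepsilon^2)$ on the real axis. Since $|m_2|^2/|m|^2\le q$, we have $|Gm|^2/|m|^2=|G_{11}|^2+O(\varepsilon^2+q)$. Both $|Gm|/|m|$ and $|G_{11}|$ are comparable to $1$, so
\begin{equation}\label{hf}
\sigma(h'-h)=f+O(\varepsilon^2+q+q'+D^{-100}).
\end{equation}
If $\varepsilon(x)$ is not small, \eqref{hf} holds with $f=0$.

Consider the bounded harmonic function on the strip $0<\eta<2\ell$ whose boundary values are $f$ on the segment $\{\eta=2\ell,\ |\re z-s|<N/2\}$ and zero elsewhere. Compare it with $f$ on the rectangle below this segment. The vertical sides have harmonic measure $O(e^{-cN/\ell})$ at $s+i\ell$. This is $O(D^{-200})$, because $\ell\le D^{6/7}$. Hence
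\[
\Big|f(s+i\ell)-\int_{|r-s|<N/2}\omega(s-r)f(r+2i\ell)\,dr\Big|\lesssim\varepsilon^2+D^{-100}.
\]
The range $|r-s|\ge N/2$ contributes $O(D^{-100})$ to $\D(h'-h)(s)$, since $|h|+|h'|\le\Lambda+\Lambda'\lesssim D$. Altogether
\[
|\D(h'-h)(s)|\lesssim\varepsilon(x)^2+\D^+(q+q')(s)+D^{-100}.
\]
We integrate in $x$, using Lemma \ref{off} and \eqref{H}, and obtain \eqref{flux}.
\end{proof}

Let $D_j=100\cdot2^jL$. For $c\in D_j\Z$ put $\phi^{j,c}=\chi((\cdot-c)/2D_j)\phi$, and let $\Lambda^{j,c}$ be the function $\Lambda$ of this datum. Define
\[
E(t)=L\log R+\sum_{c\in D_0\Z}\ \int_{|4ts-c|\le D_0/2}\D^+\Lambda^{0,c}(s)\,ds .
\]

\begin{prop}\label{transport}
Let $\phi$ be supported in $[-4R,4R]$. Then $E(t)\lesssim R$, and
\begin{equation}\label{Eav}
\frac1\tau\int_0^\tau E(t)\,dt\lesssim L\log R\qquad(0<\tau\le T).
\end{equation}
For every $x_0\in[-L,L]$,
\begin{equation}\label{tr}
\frac1L\int_{|x|\le3L}\int_\R\big|\nu(t,x;s)-\nu(0,x_0+4ts;s)\big|\,ds\,dx\lesssim E(t).
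\end{equation}
Moreover,
\begin{equation}\label{mass}
\int_{|x|\le2L}|u(t,x)|^2dx+\frac1L\int_{|x|\le L}d(t,x)\,dx\lesssim E(t).
\end{equation}
\end{prop}

\begin{proof}
By the trace formula, $\int\D^+\Lambda^{j,c}ds\lesssim\|\phi^{j,c}\|_{L^2}^2\lesssim D_j$, and the sum over $c$ of these integrals is $O(R)$. Hence $E\lesssim R$. For fixed $s$, the set of $t\in(0,\tau)$ with $|4ts-c|\le D_0/2$ has measure $O(\tau D_0/(D_0+|c|))$. Only $|c|\le5R$ contributes to $E$, and summation gives \eqref{Eav}.

For \eqref{tr}, fix $s$ and put $X=x_0+4ts$. We have to estimate $\D h(s)$.

If $|4ts|>16R$, we apply \eqref{flux} with $\phi'=0$ and $D=2t|s|$. Then $h'=0$. The integral of the right side of \eqref{flux} over these $s$ is $O(1+R/L\ell)=O(L)$.

If $|4ts|\le16R$, let $c_j$ be a point of $D_j\Z$ nearest to $4ts$, and let $h^j$ belong to the datum $\phi^{j,c_j}$. This datum agrees with $\phi$ on $[X-D_j,X+D_j]$. It equals $\phi$ as soon as $D_j\ge21R$. Thus
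\[
h=h^0+\sum_j(h^{j+1}-h^j)
\]
with $O(\log R)$ terms. Since $|h^0|\le\Lambda^{0,c_0}$, the first term contributes $O(E(t))$ to \eqref{tr}. To each of the others we apply \eqref{flux} with $D=D_j$, and integrate over $|s|\le4R/t$. In the middle term of \eqref{flux} we bound $\Lambda^{j,c_j}$ by $\sum_c\Lambda^{j,c}$. The result for each $j$ is
\[
\lesssim\frac{Rt}{LD_j}+\frac R{L\ell}+\frac{R}{t}L^{-100}\lesssim L .
\]
This proves \eqref{tr}. Its mirror image holds for $\tilde\nu$, with the same $E$.

At $t=0$ and $\eta\geq\ell$, the identity $a=m_1n_2(1-w\tilde w)$ and Lemma \ref{zero} give $\Lambda-H-\tilde H=O(q+\tilde q)$. By \eqref{H}, the mean over $x_0\in[-L,L]$ of
\[
\int\D^+[(q+\tilde q)(0,x_0+4ts,\cdot)](s)\,ds
\]
is $O(R/L\ell)=O(L)$. Since $\int\D\Lambda=\|\phi\|_{L^2}^2$, we can choose $x_0$ with
\[
\int(\nu+\tilde\nu)(0,x_0+4ts;s)\,ds=\|\phi\|_{L^2}^2+O(L).
\]
For $x_1\le x_2$, conservation of mass gives
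\[
\int_{x_1}^{x_2}|u(t)|^2dx+d(t,x_1)+\tilde d(t,x_2)=\|\phi\|_{L^2}^2-\int\big(\nu(t,x_1;s)+\tilde\nu(t,x_2;s)\big)ds .
\]
The three terms on the left are nonnegative. Average over $x_2\in[2L,3L]$, and over $x_1\in[-3L,-2L]$ or $x_1\in[-L,L]$. By \eqref{tr} and the choice of $x_0$, the right side becomes $O(E(t))$. This proves \eqref{mass}.
\end{proof}

\subsection{Computation of the phase}
Now let $\phi,\phi'$ be supported in $[-4R,4R]$ and agree on $[-R,R]$. Put $\E=E+E'$ and $I=(-L,L)$. Lemma \ref{comp} applies with $s=X=0$ and $D=R$, and here $N\gtrsim R$. At $z=0$, Lemma \ref{off}, \eqref{mass} and \eqref{ode} give
\begin{equation}\label{G1}
\begin{gathered}
\|G_{12}\|_{L^2(I)}\lesssim \E^{1/2}/R,\qquad \|\pa_xG\|_{L^2(I)}\lesssim\E^{1/2},\\
\|G_{12}\|_{L^\infty(I)}^2+\|\pa_xG_{11}\|_{L^1(I)}\lesssim \E/R .
\end{gathered}
\end{equation}
By \eqref{real} there is therefore a real number $\gamma=\gamma(t)$ such that
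\begin{equation}\label{G2}
\|G_{11}-e^{i\gamma}\|_{L^\infty(I)}\lesssim\E/R .
\end{equation}
The first equation in \eqref{ode} now reads
\begin{equation}\label{G3}
u'\overline{G_{11}}-uG_{11}=\pa_xG_{12},
\end{equation}
and we conclude that
\begin{equation}\label{modphase}
\|u'(t)-e^{2i\gamma}u(t)\|_{H^{-1}(I)}\lesssim\E^{3/2}/R\lesssim\E R^{-1/2}.
\end{equation}

It remains to identify $\gamma$. Put $b_t=(1-\chi(4y/R))k_t$. This function is $O(1/R)$ and is supported where $|s|\gtrsim R$. By \eqref{w0S},
\[
\rho_0:=\D[2\eta|w_0|^2]=2S_{g_\ell}\phi-2\omega*_sS_{g_{2\ell}}\phi .
\]
Define
\[
B(t)=\Big|\iint b_t(\rho_0-S\phi)\Big|+\Big|\iint b_t(\rho_0'-S\phi')\Big| .
\]

\begin{prop}\label{phase}
For $R^{4/5}\le\lambda\le R$,
\begin{equation}\label{ph}
\big|e^{i\gamma}-e^{-2i\sigma(\Gamma_{\phi'}(t)-\Gamma_\phi(t))}\big|\lesssim(\E/\lambda)^{1/2}+\lambda/R+B(t).
\end{equation}
Moreover, $\frac1\tau\int_0^\tau B\,dt\lesssim\ell R^{-1}\log R$ for $0<\tau\le T$.
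\end{prop}

\begin{proof}
We may assume that the right side of \eqref{ph} is small. By \eqref{tr} with $x_0=0$ and by \eqref{mass}, there is $x\in I$ such that, for both data,
\[
d(t,x)+\int|\nu(t,x;s)-\nu(0,4ts;s)|\,ds\lesssim\E .
\]
Let $\rho(y,s)=\pa_y\nu(0,y;s)=\D[2\eta q(0,y,\cdot)](s)$. Apply Lemma \ref{rep} at $(t,x)$ and at $(0,0)$, where $d\lesssim1$. Since $R\ell/\lambda^2\le\lambda/R$, we get
\[
\Phi:=\frac{m_1(t,x,i\lambda)}{m_1(0,0,i\lambda)}=\exp\Big(\frac{i\sigma}2\int\!\!\int_0^{4ts}\frac{\rho(y,s)}{i\lambda-s}\,dy\,ds+O\Big(\frac\E\lambda+\frac\lambda R\Big)\Big),
\]
together with $|w(t,x,i\lambda)|\le1$. The same holds for $\phi'$. By Cauchy's estimate, $G(i\lambda)=G(0)+O(\lambda/R)$. So the first component of \eqref{key}, with \eqref{G1} and \eqref{G2}, gives
\[
\Phi'/\Phi=(G_{11}+G_{12}w)(i\lambda)+O(e^{-\lambda R/2})=e^{i\gamma}+O\big((\E/R)^{1/2}+\lambda/R\big).
\]

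We next compute the exponent of $\Phi'/\Phi$. By parts (2) and (3) of Lemma \ref{zero}, $\iint_{|y|\le R/2}|\rho'-\rho|\lesssim R^{-10}$. So we may insert the factor $1-\chi(4y/R)$. After that $|s|\gtrsim R$, and $(i\lambda-s)^{-1}=-s^{-1}+O(\lambda/R^2)$. Since $\|\rho\|_{L^1}+\|\rho'\|_{L^1}\lesssim R$,
\[
\int\!\!\int_0^{4ts}\frac{\rho'-\rho}{i\lambda-s}\,dy\,ds=-4\iint b_t(\rho'-\rho)+O(\lambda/R).
\]
Part (1) of Lemma \ref{zero} gives $\int2\eta\big|q-|w_0|^2\big|dy\lesssim\Lambda/\eta$, so $\|\rho-\rho_0\|_{L^1}\lesssim R/\ell$. With Lemma \ref{lin} it follows that
\[
\iint b_t(\rho'-\rho)=\Gamma_{\phi'}(t)-\Gamma_\phi(t)+O(\ell^{-1}+B(t)).
\]
This proves \eqref{ph}.

To estimate $B$, let $r(y,s)=\min(y/4s,\tau)$ if $ys>0$, and $r=\tau$ otherwise. For $t<\tau$,
\[
b_t(y,s)=\frac{1-\chi(4y/R)}{|y|}\;r\,1_{\{r<t\}} .
\]
The function $r$ has Lipschitz constant $O(1/R)$ on each half-plane $\pm y\ge R/4$. The map $r\mapsto r1_{\{r<\cdot\}}$ is $2$-Lipschitz from $[0,\tau]$ to $L^1((0,\tau),dt/\tau)$. Therefore, for $p,p'\in\R^2$,
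\[
\frac1\tau\int_0^\tau|b_t(p+p')-b_t(p)|\,dt\lesssim\frac1R\min\Big(1,\frac{|p'|}R\Big).
\]
If $\|f\|_{L^1}\lesssim R$ and $K$ is a probability measure on $\R^2$, then
\[
\frac1\tau\int_0^\tau\Big|\iint b_t(f*K-f)\Big|dt\lesssim\int\min(1,|p'|/R)\,dK(p').
\]
We use this with $K=S_gg$, with $K=S_{g_\eta}g$ for $\eta=\ell,2\ell$, and with $K=2\omega(s)ds$ on the $s$-axis. The marginals of these measures have tails at most of Cauchy type, of width $O(\ell)$. So the right side is $O(\ell R^{-1}\log R)$ in each case. By \eqref{swap}, we may thus replace $S_{g_\ell}\phi$ and $2\omega*_sS_{g_{2\ell}}\phi$ in $\rho_0$ by $S\phi$, with an error of this size.
\end{proof}

\subsection{Proofs of Proposition \ref{local} and Theorem \ref{main}}
First let $\phi,\phi'$ be as in Section 3.2, with $R$ so large that $L\ge T$. Take $\lambda=R^{4/5}$. For $R^{-5}\le t\le T$, we combine \eqref{mass}, \eqref{modphase} and \eqref{ph}. Since $B\lesssim1$, this gives
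\[
\|v[\phi'](t)-v[\phi](t)\|_{H^{-1}(I)}\lesssim\E R^{-2/5}+\E^{1/2}R^{-1/5}+(\E B)^{1/2}.
\]
Over any interval $(0,\tau)$, the mean of $\E$ is $O(R^{7/20}\log R)$ and the mean of $B$ is $O(R^{-7/10}\log R)$. So the mean of the right side is $O(R^{-1/40}\log R)$.

For $0<t\le R^{-5}$, the local theory in $L^2$ \cite{Ts} gives $\|u(t)-U(t)\phi\|_{L^2}\lesssim t^{1/2}\|\phi\|_{L^2}^3$. Also $\Gamma_\phi(t)\le t\|\phi\|_{L^2}^2$. Hence
\begin{equation}\label{short}
\|u(t)-\phi\|_{H^{-1}(\R)}+\|v[\phi](t)-\phi\|_{H^{-1}(\R)}\lesssim R^{-1},
\end{equation}
and the same holds for $\phi'$. Altogether $\|v[\phi']-v[\phi]\|_T\lesssim R^{-1/50}$.

The map $\phi\mapsto v[\phi]$ is continuous from $L^2$ to $C([-T,T];L^2)$. Approximating separately on $(-R,R)$ and outside, we may therefore drop the smoothness of the data. For any $\phi\in\B_A$, we apply the estimate to the pairs $\phi_{2^kR},\phi_{2^{k+1}R}$. It shows that $v[\phi_{2^kR}]$ converges in $Z$ as $k\to\infty$. Applied to pairs $\phi_R,\phi_{R'}$ with $R\le R'\le2R$, it shows that the limit does not depend on $R$. If $\phi\in L^2$, the limit is $v[\phi]$. In general we take it as the definition of $v[\phi]$. Then
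\begin{equation}\label{rate}
\|v[\phi]-v[\phi_R]\|_T\lesssim R^{-1/50}\qquad(\phi\in\B_A,\ R\geq R_0).
\end{equation}
In particular $\|v[\phi]\|_T\lesssim1$, which settles Proposition \ref{local} for bounded $R$. For large $R$ it follows by applying the estimate once more to $\phi_R$ and $\phi'_R$. The proof shows that the proposition holds for all $\phi,\phi'\in\B_A$.

By \eqref{rate}, the map $\phi\mapsto v[\phi]$ is a uniform limit on $\B_A$ of the continuous maps $\phi\mapsto v[\phi_R]$. So it is continuous. Finally, \eqref{data} holds for $\phi_R$, and $\phi_R=\phi$ on $(-T,T)$. By \eqref{rate}, the upper limit in \eqref{data} is $O(R^{-1/50})$ for every large $R$. This proves Theorem \ref{main}.\qed

\section{Proof of the corollaries}
\subsection{Proof of Corollary \ref{life}}
Let $\phi^R=\phi1_{[-R,R]}$. We have $k_t\le t/|y|$ and $\int S\phi\,ds\lesssim1$. So Lemma \ref{lin} gives, uniformly for $0<t\le T$,
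\[
\Gamma_{\phi^R}(t)=\iint_{|y|\le R}k_t\,S\phi\,dy\,ds+O(R^{-1/2}).
\]
The integral increases to $\Gamma_\phi(t)$. Since $k_t$ increases with $t$, the convergence is uniform on $[0,T]$ when $T<T^*$. As $u^R=e^{-4i\sigma\Gamma_{\phi^R}}v[\phi^R]$, statement (1) follows from Theorem \ref{main}.

By Proposition \ref{local}, $\sum_k\|v[\phi^{R_k}]-v[\phi]\|_T\lesssim\sum_k k^{-2}$. Hence $v[\phi^{R_k}](t)\to v[\phi](t)$ for almost every $t$. For $t>T^*$ the numbers $\Gamma_{\phi^{R_k}}(t)$ tend to infinity. Their increments are $O(\log(R_{k+1}/R_k)+R_k^{-1/2})$ and tend to zero. So they accumulate at every point modulo $\pi/2$, which proves (2).

For (3), note that $\Gamma_\phi(t)\lesssim1+\int_{|y|\ge1}|y|^{-1}(|\phi|^2*g^2)(y)\,dy$. This is finite for $\phi\in L^p$ by H\"older's inequality. In the random case the mean of $S\phi(y,s)$ does not depend on $y$, and so $\mathbb E\,\Gamma_\phi(t)=t\,\mathbb E\int_0^1|\phi|^2dx<\infty$.\qed

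\subsection{Proof of Corollary \ref{holder}}
We may assume $\alpha\le1/5$. Constants may now depend also on $\alpha$ and on $\|\phi\|_{H^\alpha_\ul}$. It suffices to prove that
\begin{equation}\label{unif}
\sup_{0\le t\le T}\|u[\phi_{2R}](t)-u[\phi_R](t)\|_{H^{-1}(-T,T)}\lesssim R^{-\alpha/4}
\end{equation}
for large dyadic $R$, since one then concludes as in Section 3.3. After mollifying $\phi$, we apply Section 3.2 to the pair $\phi_R,\phi_{2R}$, whose solutions we call $u,u'$.

Let $f$ be one of these two data or one of their pieces, and let $\eta\in\{\ell,2\ell\}$. By Lemma \ref{zero} and \eqref{w0S}, the function $\Lambda$ of $f$ satisfies $\Lambda(s+i\eta)\lesssim\int S_{g_\eta}f(y,s)\,dy$. The formula for this marginal shows that
\[
\iint_{|s|\gtrsim\sqrt R}(S_{g_\eta}f+Sf)\lesssim(R^{-\alpha}+\ell R^{-1/2})\|f\|_{H^\alpha}^2\lesssim R^{-\alpha}\|f\|_{H^\alpha}^2 .
\]
In $E(t)$, the terms with $|c|\le\sqrt R$ contribute $O(\sqrt R)$, and the others involve only $|s|\gtrsim\sqrt R$. Hence, for all $R^{-5}\le t\le T$,
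\[
\E\lesssim R^{1-\alpha},\qquad B(t)+|\Gamma_{\phi_{2R}}(t)-\Gamma_{\phi_R}(t)|\lesssim R^{-\alpha}.
\]
Taking $\lambda=R^{1-\alpha/2}$ in \eqref{ph}, we get $|e^{i\gamma}-1|\lesssim R^{-\alpha/4}$.

Interpolate between the $L^1$ and $L^2$ bounds for $\pa_xG_{11}$ in \eqref{G1}, and use \eqref{G2}. For some $r\in(1,2)$ close to $1$ this gives
\[
\|G_{11}-1\|_{W^{1,r}(-T,T)}+\|G_{12}\|_{L^\infty(-T,T)}\lesssim R^{-\alpha/4}.
\]
Let $Y$ be the dual of $W^{1,r}_0(-T,T)$. The algebra $W^{1,r}$ acts on $Y$ by multiplication, so \eqref{G3} yields
\[
\|u'(t)-u(t)\|_Y\lesssim R^{-\alpha/4}(1+\|u(t)\|_Y).
\]
This also holds for $t\le R^{-5}$. Indeed, \eqref{short} and the mass bound give $\|u(t)-\phi_R\|_{H^{-1/2}}\lesssim R^{-1/4}$, likewise for $u'$, and $W^{1,r}_0\subset H^{1/2}$. Iterating over dyadic $R$, we see that $\|u[\phi_R](t)\|_Y$ stays bounded. Since $Y\subset H^{-1}(-T,T)$, \eqref{unif} follows.

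For $\alpha=0$, take $0\ne\phi\in C_c^\infty$ and $\phi^{(k)}=\phi+e^{-ix^2/4}1_{[k,2k]}$. Then $\phi^{(k)}\to\phi$ in some $\B_A$. The spectrogram of $e^{-ix^2/4}$ is a Gaussian probability density in $s-y/4$. So Lemma \ref{lin} gives $\Gamma_{\phi^{(k)}}(t)\to\Gamma_\phi(t)+\log2$ for $t>1$. By Theorem \ref{main}, $u[\phi^{(k)}]\to e^{-4i\sigma\log2}u[\phi]\ne u[\phi]$ in $L^1(1,2;H^{-1}_\loc)$.\qed

\subsection{Proof of Corollary \ref{filament}}
Let $\sigma=-1$ and $X=0$, and identify $\mathfrak{su}(2)$ with $\R^3$. By Sym's formula \cite{Sy}, $\mathbf c=F^{-1}\pa_zF|_{z=0}$ is a unit speed solution of $\mathbf c_t=\mathbf c_x\times\mathbf c_{xx}$ with curvature $2|u|$. Up to a fixed rigid motion, $\mathbf c_0$ arises in this way from a smooth $\phi$ with $|\phi|=\kappa/2$, and $\mathbf c_R$ arises from $\phi_R$.

Let $R\le R'\le2R$ and $0<t\le T$, $|x|\le T$. Since $F$ and $G$ are unitary for real $z$,
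\[
|\mathbf c_{R'}-\mathbf c_R|\lesssim\|\pa_zG(t,x,0)\| .
\]
By Lemma \ref{loc}, on a disc $|z|\le cR$ we have
\[
\log\|G\|\lesssim K:=1+R^{-1}\int_{|x|\le4R}|\phi|^2dx .
\]
The subharmonic function $\log\|G\|$ vanishes on the real axis, so it is $O(K|\im z|/R)$ for $|z|\le cR/2$. Cauchy's estimate on a circle of radius comparable to $R/K$ gives $\|\pa_zG(t,x,0)\|\lesssim K/R$. By the assumption on $\kappa$, this is summable over dyadic $R$.\qed

\begin{thebibliography}{99}
\bibitem{BV} V. Banica and L. Vega, The initial value problem for the binormal flow with rough data, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem{BM} D. Bilman and P. D. Miller, A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation, Comm. Pure Appl. Math. 72 (2019).
\bibitem{BS} J. L. Bona and J.-C. Saut, Dispersive blow-up II. Schr\"odinger-type equations, optical and oceanic rogue waves, Chin. Ann. Math. Ser. B 31 (2010).
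\bibitem{Bo} J. Bourgain, Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation, Comm. Math. Phys. 176 (1996).
\bibitem{Ch} M. Christ, Power series solution of a nonlinear Schr\"odinger equation, Ann. of Math. Stud. 163, Princeton Univ. Press, 2007.
\bibitem{DSS1} B. Dodson, A. Soffer and T. Spencer, The nonlinear Schr\"odinger equation on $\Z$ and $\R$ with bounded initial data: examples and conjectures, J. Stat. Phys. 180 (2020).
\bibitem{DSS2} B. Dodson, A. Soffer and T. Spencer, Global well-posedness for the cubic nonlinear Schr\"odinger equation with initial data lying in $L^p$-based Sobolev spaces, arXiv:2012.14355.
\bibitem{FT} L. D. Faddeev and L. A. Takhtajan, Hamiltonian Methods in the Theory of Solitons, Springer, 1987.
\bibitem{Gr} K. Gr\"ochenig, Foundations of Time-Frequency Analysis, Birkh\"auser, 2001.
\bibitem{GO} Z. Guo and T. Oh, Non-existence of solutions for the periodic cubic NLS below $L^2$, Int. Math. Res. Not. (2018).
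\bibitem{HKV} B. Harrop-Griffiths, R. Killip and M. Vi\c san, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$, Forum Math. Pi 12 (2024).
\bibitem{Ha} H. Hasimoto, A soliton on a vortex filament, J. Fluid Mech. 51 (1972).
\bibitem{H1} R. Hyakuna, Well-posedness for the 1D cubic nonlinear Schr\"odinger equation in $L^p$, $p>2$, arXiv:2204.06202.
\bibitem{H2} R. Hyakuna, Global well-posedness for the 1D cubic nonlinear Schr\"odinger equation in $L^p$, $p>2$, arXiv:2506.08554.
\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, On the ill-posedness of some canonical dispersive equations, Duke Math. J. 106 (2001).
\bibitem{K1} F. Klaus, Wellposedness of NLS in modulation spaces, arXiv:2204.04957.
\bibitem{K2} F. Klaus, Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\R)$, arXiv:2609.29147.
\bibitem{Ko} S. Kotani, Construction of KdV flow, arXiv:2107.05428.
\bibitem{KWXZ} S. Kotani, Y. Wang, J. Xu and S. Zhang, Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions, arXiv:2609.23324.
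\bibitem{Sch} R. Schippa, On smoothing estimates in modulation spaces and the nonlinear Schr\"odinger equation with slowly decaying initial data, J. Funct. Anal. 282 (2022).
\bibitem{Si} B. Simon, A new approach to inverse spectral theory, I. Fundamental formalism, Ann. of Math. 150 (1999).
\bibitem{Sy} A. Sym, Soliton surfaces and their applications, Lecture Notes in Phys. 239, Springer, 1985.
\bibitem{Ts} Y. Tsutsumi, $L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups, Funkcial. Ekvac. 30 (1987).
\bibitem{Zh} Y. Zhou, Cauchy problem of nonlinear Schr\"odinger equation with initial data in Sobolev space $W^{s,p}$ for $p<2$, Trans. Amer. Math. Soc. 362 (2010).
\end{thebibliography}
\end{document}
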